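\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Uniqueness in law for infinite systems of branching diffusions
with rates that may vanish}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study countable systems of Feller diffusions whose branching and
immigration rates depend on the whole configuration. On an index set of
polynomial growth we prove uniqueness in law when the square roots of the
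rates are Lipschitz functions of the square roots of the coordinates, with
constants that decay exponentially in the distance. No lower bound on the
rates and no structure of their zero sets is required. In particular,
cyclically catalytic branching on $\Z^d$ is well-posed for any number of
types.
\end{abstract}

\section{Introduction}

The subject of this paper is the system of stochastic differential equations
\begin{equation} \label{eq:sde}
  \dd X_i = \big(\beta_i(X) - \kappa X_i\big)\,\dd t
    + \sqrt{2\gamma_i(X) X_i}\,\dd B_i , \qquad i \in I .
\end{equation}
Here $I$ is finite or countable, the $B_i$ are independent Brownian motions,
and $\kappa \geq 0$ is a constant. We fix $\theta>0$ and make the following
assumptions, with constants $K,\nu\geq1$.\\[.5ex]
(i) The set $I$ has a metric $\varrho$ for which every ball of radius $r$
contains at most $K(1+r)^\nu$ points. We choose $o\in I$, put
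$w_i=\e^{-\theta\varrho(o,i)}$ and $\|x\|=\sum_i w_i|x_i|$, and take as state
space $\cE=\{x\in[0,\infty)^I : \|x\|<\infty\}$.\\[.5ex]
(ii) The rates $\beta_i,\gamma_i$ are functions $\cE\to[0,\infty)$, and
$\beta_i(0),\gamma_i(0)\leq K$.\\[.5ex]
(iii) For $f=\beta_i$ and for $f=\gamma_i$,
\begin{equation} \label{eq:lip}
  \big|\sqrt{f(x)}-\sqrt{f(x')}\big|^2
  \leq K\sum_{j\in I}\e^{-4\theta\varrho(i,j)}
     \Big(\sqrt{x_j}-\sqrt{x'_j}\Big)^2 ,
  \qquad x,x'\in\cE .
\end{equation}
By a solution we mean a weak solution with continuous paths in $\cE$.

The coordinate $X_i$ is the mass of a population that branches at rate
$\gamma_i(X)$. The term $\beta_i(X)$ accounts for migration, mutation,
immigration and growth. Assumption (iii) is a Lipschitz condition for the
Hellinger distance. It holds for affine rates with non-negative, exponentially
decaying coefficients. It also holds for every non-negative $C^2$ function of
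finitely many such rates, subject to bounds on the derivatives. The rates may
therefore vanish on open sets, on faces of the orthant, or on complicated
closed sets. The diffusion coefficient in (\ref{eq:sde}) is in general only
H\"older continuous of order $1/2$, also as a function of the other
coordinates. Passing to the variables $\sqrt{X_i}$ does not give a Lipschitz
equation, since it produces a drift that is singular at $X_i=0$.

The main example is cyclically catalytic branching on the lattice,
\begin{equation} \label{eq:cyclic}
  \dd X^a_k=\sum_{l\in\Z^d}\big(q_a(l,k)X^a_l-q_a(k,l)X^a_k\big)\dd t
    +\sqrt{2c_aX^{a+1}_kX^a_k}\,\dd B^a_k ,
\end{equation}
with sites $k\in\Z^d$ and types $a\in\Z/M\Z$. For two types with a common
migration kernel this is the mutually catalytic model of Dawson and Perkins
\cite{DP98}, where uniqueness in law follows from the self-duality of Mytnik
\cite{My}. That duality does not extend to $M\geq3$. The absence of a
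uniqueness theorem for the spatial models with more types is pointed out in
the introduction of \cite{BP08}; see \cite{FX} for the analogue of
(\ref{eq:cyclic}) on the line.

When $\gamma_i$ depends only on $x_i$, the Yamada--Watanabe method is
available, see \cite{SS}. Strictly positive interactive rates were treated in
\cite{ABBP,BP03} for finite $I$, and in \cite{BP04} for countable $I$.
Vanishing rates were studied by Dawson and Perkins \cite{DP06}, Bass and
Perkins \cite{BP08} and Kliem \cite{Kl}. In these three papers $I$ is finite,
a vanishing rate is a positive function times a sum of coordinates, and the
drift of each catalyst and reactant points strictly inward. Initial points at
which a reactant vanishes together with its catalysts are excluded. In return
the coefficients need only be H\"older continuous or continuous, so those
results are not contained in ours. Pathwise uniqueness for particular finite
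catalytic systems is proved in \cite{DFX,He,XX1}. In continuous space, Xiong
and Xu \cite{XX2} obtain pathwise Hellinger stability for cyclic equations
with mutation and immigration, and Li, Xiong and Yang \cite{LXY} prove
uniqueness in law for a scalar equation with a strictly positive density
dependent rate.

Our main result needs neither positivity nor a network structure.

\begin{theorem} \label{th:main}
Assume (i), (ii) and (iii). For each $x\in\cE$ the system (\ref{eq:sde}) has
a solution with $X(0)=x$. Any two solutions with the same initial
distribution have the same law on $C([0,\infty),\cE)$.
\end{theorem}

This covers (\ref{eq:cyclic}) for all $d$ and $M$ and all $c_a\geq0$, when
$0\leq q_a(k,l)\leq C\exp(-c|k-l|^\tau)$ for some $c>0$ and $0<\tau\leq1$.
The kernels may differ between types and need not be symmetric or translation
invariant. All initial configurations of polynomial growth are allowed. The
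Lipschitz exponent in (iii) cannot be lowered, even if $I$ has two elements.
The theorem does not address pathwise uniqueness, and our proof does not
reach index sets of exponential growth or kernels with polynomial tails.

Let $\PP_x$ be the law of the solution starting at $x$. For $J\subset I$, the
\emph{system restricted to $J$} is (\ref{eq:sde}) with $\beta_i$ and
$\gamma_i$ replaced by $0$ for $i\notin J$.

\begin{theorem} \label{th:feller}
Assume (i), (ii) and (iii). Then $x\mapsto\PP_x$ is weakly continuous and
$(\PP_x)_{x\in\cE}$ is a strong Markov family. If $J_m\uparrow I$ and
$x^m\to x$ in $\cE$, the solution of the system restricted to $J_m$ and
started at $x^m$ converges in law to $\PP_x$.
\end{theorem}

To prove uniqueness we choose one of two solutions by tossing a coin. We then
try to guess the outcome from independent Poisson variables with means
$\lambda_iX_i(t)$. For constant rates such a sample evolves as a birth and
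death process. This is the known Poisson representation of branching
diffusions, see e.g.\ \cite{KR}, and it implies that the information in the
sample cannot increase with $t$. For variable rates there are error terms. By
(iii) each of them contains the square root of a rate as a factor, and this
factor is absorbed by the loss of information that the same rate causes. The
remainder is controlled by the gain from sampling more densely near the site
in question. Adding independent Poisson samples in small steps is a device
from information theory \cite{GSV}. Finally we maximize over the intensities
$\lambda$ with a penalty, as is done in the theory of viscosity solutions
\cite{CIL}. This makes the remainders summable over the sites.

Section~\ref{sec:existence} contains the moment bound and the existence
proof. In section~\ref{sec:sampling} we introduce the Poisson sample and
compute the time derivative of its information as a sum over sites. One term
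of this sum is estimated in section~\ref{sec:site}, and the terms are added
up in section~\ref{sec:sum}, which completes the proof of
Theorem~\ref{th:main}. Theorem~\ref{th:feller} is proved in
section~\ref{sec:feller}. The last section gives examples of rates, and a
counterexample for H\"older exponents below one.

Unimportant constants are all written $C$. They may depend on
$K,\nu,\theta,\kappa$, and on any parameter shown as a subscript. The norm of
$L^p$ of a probability space is written $\|\cdot\|_p$, and $0/0$ is read
as $0$.

\section{Existence\label{sec:existence}}

The arguments of this section are standard. By (i),
\begin{equation} \label{eq:summable}
  \sup_i\sum_j\e^{-c\varrho(i,j)}<\infty \qquad\text{for every } c>0 .
\end{equation}
Taking $x'=0$ in (\ref{eq:lip}) gives
$\beta_i(x)+\gamma_i(x)\leq C+C\sum_j\e^{-4\theta\varrho(i,j)}x_j$. Therefore
\begin{equation} \label{eq:growth}
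  \sum_i w_i\big(\beta_i(x)+\gamma_i(x)\big)\leq C(1+\|x\|) .
\end{equation}
The only properties of the weights needed here are a bound for $\sum_iw_i$ and
the inequality $w_i\leq\e^{2\theta\varrho(i,j)}w_j$. The rates are continuous
on $\cE$, since $(\sqrt a-\sqrt b)^2\leq|a-b|$. The restricted systems satisfy
(ii) and (iii) with the same constants. We write
\[
  A_i=\gamma_i(x)x_i\partial_i^2+(\beta_i(x)-\kappa x_i)\partial_i .
\]

\begin{lemma} \label{lem:moment}
Every solution satisfies
$\E\sup_{t\leq T}\|X(t)\|^2\leq C_T(1+\E\|X(0)\|^2)$.
\end{lemma}

\begin{proof}
We may assume that the right hand side is finite. Let $J$ be finite. By
(\ref{eq:growth}), the drift of $\sum_{i\in J}w_iX_i$ is at most
$C(1+\|X\|)$, and its quadratic variation has density
$2\sum_{i\in J}(w_i\gamma_i(X))(w_iX_i)\leq C(1+\|X\|)^2$. Stop the process
when $\|X\|\geq R$, apply Doob's inequality, and let $J\uparrow I$.
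Gronwall's lemma gives a bound independent of $R$.
\end{proof}

\begin{lemma} \label{lem:tight}
Let $J_m\uparrow I$ and $x^m\to x$ in $\cE$. Let $X^m$ solve the system
restricted to $J_m$, with $X^m(0)=x^m$. Then the laws of the $X^m$ are tight
on $C([0,\infty),\cE)$, and every limit point is the law of a solution of
(\ref{eq:sde}) starting at $x$.
\end{lemma}

\begin{proof}
The series $\sum_iw_i(1+x_i^m)$ converges uniformly in $m$. Hence there is a
non-decreasing $\psi\geq1$, tending to infinity so slowly that
$\psi(r+s)\leq\e^{\theta s}\psi(r)$ for $r,s\geq0$ and
\[
  \sup_m\sum_iw_i'(1+x^m_i)<\infty ,\qquad w_i'=w_i\psi(\varrho(o,i)) .
\]
Apply Lemma~\ref{lem:moment} with the weights
$w_i\min(\psi(\varrho(o,i)),R)$ and let $R\to\infty$. It follows that
$\sup_{t\leq T}\sum_iw'_iX^m_i(t)$ is bounded in $L^2$. The sets
$\{x:\sum_iw_i'x_i\leq R\}$ are compact in $\cE$. On each of them the norm
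topology is the product topology, and the coefficients of any one equation
are bounded. This proves tightness.

Let $f$ be a smooth compactly supported function of finitely many
coordinates. Then $\sum_iA_if$ is continuous on $\cE$ and bounded by
$C_f(1+\|x\|)$. By Lemma~\ref{lem:moment} the martingale property of
$f(X^m(t))-\int_0^t\sum_iA_if(X^m)\,\dd s$, which holds for large $m$, passes
to the limit. Under a limit law the processes
$X_i(t)-x_i-\int_0^t(\beta_i(X)-\kappa X_i)\,\dd s$ are thus orthogonal
continuous local martingales with quadratic variations
$2\int_0^t\gamma_i(X)X_i\,\dd s$. On an enlarged probability space they are
stochastic integrals with respect to independent Brownian motions, see
\cite[section 5.3]{EK}.
\end{proof}

Suppose that $J$ is finite and that the initial value vanishes outside $J$.
The restricted system is then a finite system with continuous coefficients of
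linear growth. Extend the coefficients to $\R^J$ by replacing each coordinate
by its positive part. A weak solution exists \cite[section 5.3]{EK}. It stays
non-negative, because on $\{x_i\leq0\}$ the $i$-th equation has no noise and
a non-negative drift. Lemma~\ref{lem:tight}, with finite $J_m$ and
$x^m=x1_{J_m}$, now proves the existence statement of Theorem~\ref{th:main}.

\section{Poisson sampling\label{sec:sampling}}

We call $\lambda\in[0,\infty)^I$ a \emph{profile} if
\begin{equation} \label{eq:profile}
  \lambda_i\leq\e^{3\theta\varrho(i,j)}\lambda_j\quad\text{for all }i,j,
  \qquad
  \Pi(\lambda):=\sum_i\frac{\sqrt{\lambda_i}}{w_i}<\infty .
\end{equation}
A profile is either zero or everywhere positive, and it satisfies
$\lambda_i\leq\Pi(\lambda)^2w_i^2$. The profiles form a convex cone, on which
$\Pi$ is subadditive. This cone contains the vectors $u^i$ given by
$u^i_j=\e^{-3\theta\varrho(i,j)}$. Indeed, by (\ref{eq:summable}),
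\begin{equation} \label{eq:atom}
  \Pi(cu^i)\leq\frac{\sqrt c}{w_i}\sum_j\e^{-\theta\varrho(i,j)/2}
  \leq C\frac{\sqrt c}{w_i} ,\qquad c\geq0 .
\end{equation}

A \emph{$\lambda$-sample} of $x\in\cE$ is a family $N=(N_j)_{j\in I}$ of
independent Poisson variables with means $\lambda_jx_j$. Since
$\sum_j\lambda_jx_j<\infty$, it takes values in the countable set of finitely
supported configurations $\bn$. We write $P_\lambda\varphi(x)$ for the
expectation of $\varphi(N)$. Let $\be_i$ be the $i$-th unit vector, and put
$\nabla_i\varphi(\bn)=\varphi(\bn+\be_i)-\varphi(\bn)$. For bounded $\varphi$
the form of the Poisson weights gives
\begin{equation} \label{eq:poisson}
  \partial_iP_\lambda\varphi=\lambda_iP_\lambda\nabla_i\varphi ,\qquad
  \lambda_ix_i\,P_\lambda[\varphi(\cdot+\be_i)]=P_\lambda[\bn_i\varphi] .
\end{equation}
Using the first identity twice and then the second, we find
\begin{equation} \label{eq:current}
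  A_iP_\lambda\varphi(x)=\lambda_iP_\lambda\Big[
    \big(\gamma_i(x)(\bn_i-\lambda_ix_i)+\beta_i(x)-\kappa x_i\big)
    \nabla_i\varphi\Big](x) .
\end{equation}

\begin{lemma} \label{lem:domain}
Let $\varphi$ be bounded, and let $\lambda$ be a profile with
$\Pi(\lambda)\leq R$, $R\geq1$. Then
\begin{equation} \label{eq:crude}
  |A_iP_\lambda\varphi(x)|\leq CR^4w_i(1+\|x\|)^2\sup|\varphi| .
\end{equation}
If $X$ is a solution with $\E\|X(0)\|^2<\infty$, then
$t\mapsto\E P_\lambda\varphi(X(t))$ is continuously differentiable, with
derivative $\sum_i\E A_iP_\lambda\varphi(X(t))$.
\end{lemma}

\begin{proof}
By the first identity in (\ref{eq:poisson}),
\[
  |A_iP_\lambda\varphi|\leq
  \big(4\lambda_i^2\gamma_ix_i+2\lambda_i(\beta_i+\kappa x_i)\big)
  \sup|\varphi| .
\]
Now (\ref{eq:crude}) follows from $\lambda_i\leq R^2w_i^2$ and
(\ref{eq:growth}). The same bound holds with $\lambda1_J$ in place of
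$\lambda$. For finite $J$ the function $P_{\lambda1_J}\varphi$ depends on
finitely many coordinates and has bounded derivatives. It\^o's formula and
Lemma~\ref{lem:moment} give the integrated form of the assertion for this
function. As $J\uparrow I$, the probability that the sample has a point
outside $J$ tends to zero. So $P_{\lambda1_J}\varphi$ and each of its
derivatives converge pointwise, and we can pass to the limit by dominated
convergence. The same domination shows that the integrand is continuous
in $t$.
\end{proof}

From now on $X^+$ and $X^-$ are two solutions with
$\E\|X^\pm(0)\|^2<\infty$. Fix $t$ and a profile $\lambda$. Let
$\sigma=\pm1$ be a fair sign. Given $\sigma$, let $X$ have the law of
$X^\sigma(t)$. Given $(\sigma,X)$, let $N$ be a $\lambda$-sample of $X$. For
a function $v$ of the configuration with $|v|\leq1$ we put
\begin{equation} \label{eq:defF}
  Q(t,\lambda,v)=1-\E(\sigma-v(N))^2 ,\qquad
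  F(t,\lambda)=\max_{|v|\leq1}Q(t,\lambda,v) .
\end{equation}
The maximum is attained at $v(\bn)=\E[\sigma\,|\,N=\bn]$, where we set
$v(\bn)=0$ if $\bn$ has probability zero. Thus $F=\E v(N)^2\in[0,1]$, and
$F$ vanishes exactly when $N$ is independent of $\sigma$. In the rest of this
section and in the next, $v$ is this optimal function.

Let $\varphi_\sigma=(\sigma-v)^2$. Keeping $\lambda$ and $v$ fixed, we obtain
from Lemma~\ref{lem:domain}
\begin{equation} \label{eq:defH}
  \partial_sQ(s,\lambda,v)\big|_{s=t}=\sum_iH_i ,\qquad
  H_i=-\E\big[A_iP_\lambda\varphi_\sigma(X)\big] .
\end{equation}
We fix a site $i$, write $\av{\cdot}=\E[\,\cdot\,|\,N]$, and abbreviate
\begin{gather*}
  \beta=\beta_i(X),\qquad\gamma=\gamma_i(X),\qquad
  n=N_i,\qquad y=\lambda_iX_i,\\
  h=\sigma-v(N),\qquad D=\nabla_iv(N),\qquad U=(n-y)h+yD .
\end{gather*}
Here $|h|,|D|\leq2$. The variables $\beta,\gamma,n,y$ belong to $L^2$, by
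(\ref{eq:growth}) and Lemma~\ref{lem:moment}.

\begin{lemma} \label{lem:square}
We have $\av{h}=0$, $\av{y}D=\av{yh}$ and $\av U=0$. Moreover
\begin{equation} \label{eq:square}
  H_i\leq\lambda_i\,\E\bigg[\frac{\av{\beta h}^2}{\av\beta}
    +\frac{\av{\gamma U}^2}{\av{\gamma(n+y)}}\bigg] .
\end{equation}
\end{lemma}

\begin{proof}
The first identity holds by the choice of $v$. Note that
$h-D=\sigma-v(N+\be_i)$. For bounded $\varphi$, the second identity in
(\ref{eq:poisson}) therefore gives
\[
  \E[y(h-D)\varphi(N)]=\E[nh\,\varphi(N-\be_i);\,n\geq1]=0 .
\]
Hence $\av{y(h-D)}=0$, and $\av U=n\av h-\av{y(h-D)}=0$.

Since $\nabla_i\varphi_\sigma(N)=-(2h-D)D$, formula (\ref{eq:current}) yields
\[
  H_i=\lambda_i\,\E\big[\big(\gamma(n-y)+\beta-\kappa X_i\big)(2h-D)D\big] .
\]
The term with $\kappa$ equals $-\kappa\E[yD^2]\leq0$. Using
$(n-y)(2h-D)=2U-(n+y)D$ we get
\[
  H_i\leq\lambda_i\,\E\big[2D\av{\beta h}-D^2\av\beta
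     +2D\av{\gamma U}-D^2\av{\gamma(n+y)}\big] .
\]
It remains to apply $2Da-D^2b\leq a^2/b$ twice. In both cases $a=0$ whenever
$b=0$.
\end{proof}

For constant rates the right hand side of (\ref{eq:square}) is zero.

\section{Estimate for a single site\label{sec:site}}

The aim of this section is the following bound.

\begin{proposition} \label{prop:site}
Let $\lambda\neq0$ be a profile, let $i\in I$, and let $\eta\geq0$ be such
that
\begin{equation} \label{eq:gain}
  F(t,\lambda+c\lambda_iu^i)-F(t,\lambda)\leq\eta\sqrt c
  \qquad\text{for all }c\geq1 .
\end{equation}
Then $H_i\leq C_\delta\,\eta^{1-\delta}$ for every $0<\delta<1$. The constant
does not depend on $i,\lambda,t,\eta$ or on the two solutions.
\end{proposition}

We assume (\ref{eq:gain}) throughout the section. Put $\lambda^0=\lambda$ and
$N^0=N$. For $k\geq1$ put $\lambda^k=4^k\lambda_iu^i$, and let $N^k$ be a
$\lambda^k$-sample of $X$. All these samples are taken independently, given
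$(\sigma,X)$. Let $\cG_k$ be the $\sigma$-field generated by
$N^0,\ldots,N^k$, and let $\cG_\infty$ be generated by all samples and the
null sets. Set
\[
  v_k=\E[\sigma\,|\,\cG_k],\qquad\Delta_k=v_{k+1}-v_k .
\]
Given the sum $N^0+\dots+N^k$, the summands have a multinomial law that does
not depend on $(\sigma,X)$. Hence
$\E v_k^2=F(t,\lambda^0+\dots+\lambda^k)$. By (\ref{eq:gain}), with
$c=4+\dots+4^{k+1}\leq4^{k+2}$,
\begin{equation} \label{eq:increment}
  \E\Delta_k^2\leq\E v_{k+1}^2-\E v_0^2\leq2^{k+2}\eta .
\end{equation}

The next lemma says that the samples determine the square roots of the rates
to a known accuracy.

\begin{lemma} \label{lem:estimation}
Let $f$ be $\beta_i$, $\gamma_i$ or the coordinate $x_i$. Put
$S=\sqrt{\lambda_if(X)}$ and $S_k=\E[S\,|\,\cG_k]$. Then
\[
  \|S-S_k\|_p\leq C_p2^{-k},\qquad\|\sqrt y-\sqrt n\|_p\leq C_p ,
  \qquad k\geq0,\quad 2\leq p<\infty .
\]
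In particular $S$ is $\cG_\infty$-measurable.
\end{lemma}

\begin{proof}
If $\pi$ is a Poisson variable with mean $a$, then
$\|\sqrt\pi-\sqrt a\|_p\leq C_p$ uniformly in $a$. For $a\leq1$ this holds
because the moments of $\pi$ are bounded. For $a\geq1$ it follows from
$|\sqrt\pi-\sqrt a|\leq|\pi-a|/\sqrt a$ and $\|\pi-a\|_p\leq C_p\sqrt a$.
Conditioning on $X$, we see that the variables
$Y^k_j=(\lambda^k_jX_j)^{1/2}-(N^k_j)^{1/2}$ satisfy $\|Y^k_j\|_p\leq C_p$.
The case $k=0$, $j=i$ is the second assertion.

Let $\widehat X_j=N^k_j/\lambda^k_j$. This is a finitely supported,
$\cG_k$-measurable element of $\cE$. All three choices of $f$ satisfy
(\ref{eq:lip}). Also $\lambda^k_j\geq4^k\lambda_i\e^{-3\theta\varrho(i,j)}$,
which for $k=0$ is (\ref{eq:profile}). So
$\widehat S=(\lambda_if(\widehat X))^{1/2}$ satisfies
\[
  |S-\widehat S|^2\leq K4^{-k}\sum_j\e^{-\theta\varrho(i,j)}(Y^k_j)^2 .
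\]
Minkowski's inequality in $L^{p/2}$ and (\ref{eq:summable}) give
$\|S-\widehat S\|_p\leq C_p2^{-k}$. Finally,
$S-S_k=(S-\widehat S)-\E[S-\widehat S\,|\,\cG_k]$.
\end{proof}

\begin{lemma} \label{lem:chain}
Let $\Theta$ be integrable and $\cG_\infty$-measurable, let $\Theta_k$ be
integrable and $\cG_k$-measurable, and let $G\geq0$ be a function of $N$.
Suppose that for $k\geq0$ there are non-negative $G_k,W_k$ with
\[
  |\Theta-\Theta_k|\leq G_kW_k,\qquad\av{G_k^2}\leq9G,\qquad
  \|W_k\|_p\leq C_p2^{-k}\quad(2\leq p<\infty).
\]
Then $\E[\av{\Theta h}^2/G]\leq C_\delta\,\eta^{1-\delta}$ for $0<\delta<1$.
\end{lemma}

\begin{proof}
The $v_k$ form a bounded martingale with limit $\E[\sigma\,|\,\cG_\infty]$.
Therefore
\[
  \av{\Theta h}=\sum_{k\geq0}\av{\Theta\Delta_k}
   =\sum_{k\geq0}\av{(\Theta-\Theta_k)\Delta_k} .
\]
By the Cauchy--Schwarz inequality,
$|\av{\Theta h}|\leq3\sqrt G\sum_k\av{W_k^2\Delta_k^2}^{1/2}$. Taking $L^2$
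norms gives
\[
  \big(\E[\av{\Theta h}^2/G]\big)^{1/2}
  \leq3\sum_k\big(\E[W_k^2\Delta_k^2]\big)^{1/2} .
\]
From H\"older's inequality, $|\Delta_k|\leq2$ and (\ref{eq:increment}) we
obtain
\[
  \E[W_k^2\Delta_k^2]
  \leq\|W_k\|_{2/\delta}^2\big(\E|\Delta_k|^{2/(1-\delta)}\big)^{1-\delta}
  \leq C_\delta4^{-k}(2^k\eta)^{1-\delta}
  \leq C_\delta2^{-k}\eta^{1-\delta} .
\]
The square roots of these bounds are summable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:site}]
Let $f$ and $S$ be as in Lemma~\ref{lem:estimation}. Apply
Lemma~\ref{lem:chain} with $\Theta=S^2$, $\Theta_k=S_k^2$, $G=\av{S^2}$,
$G_k=S+S_k$ and $W_k=|S-S_k|$. This is allowed because
$\av{S_k^2}\leq\av{S^2}$. The result is
\begin{equation} \label{eq:first}
  \E\big[\av{S^2h}^2/\av{S^2}\big]\leq C_\delta\,\eta^{1-\delta} .
\end{equation}
For $f=\beta_i$ this bounds the first term in (\ref{eq:square}). For $f=x_i$
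we have $S^2=y$, and the identity $\av yD=\av{yh}$ turns (\ref{eq:first})
into
\begin{equation} \label{eq:yD}
  \E[yD^2]\leq C_\delta\,\eta^{1-\delta} .
\end{equation}

From here on $S=\sqrt{\lambda_i\gamma}$. The second term in (\ref{eq:square})
is the expectation of
\[
  V=\av{S^2U}^2/\av{S^2(n+y)} .
\]
We treat the events $n=0$ and $n\geq1$ separately.

Let $\bn$ be a configuration with $\bn_i=0$. Given $(\sigma,X)$, the
probability of $N=\bn+\be_i$ is $y$ times that of $N=\bn$. On $\{N=\bn\}$ we
have $U=-y(\sigma-v(\bn+\be_i))$. Thus
\begin{align*}
  \E[S^2U;\,N=\bn]&=-\E[S^2h;\,N=\bn+\be_i],\\
  \E[S^2(n+y);\,N=\bn]&=\E[S^2;\,N=\bn+\be_i].
\end{align*}
Dividing the square of the first line by the second, and summing over $\bn$,
we find
\[
  \E[V;\,n=0]=\E\big[\av{S^2h}^2/\av{S^2};\,n=1\big] .
\]
This is bounded by (\ref{eq:first}).

On $\{n\geq1\}$ we bound the denominator of $V$ from below by $G=n\av{S^2}$.
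Since $\av U=0$ and $S_0$ is a function of $N$,
\begin{equation} \label{eq:split}
  \av{S^2U}=\av{(S^2-S_0^2)(n-y)h}+D\av{(S^2-S_0^2)y} .
\end{equation}
Put $r=\sqrt y$, $r_k=\E[r\,|\,\cG_k]$, $\zeta=r-\sqrt n$ and
$\zeta_k=r_k-\sqrt n=\E[\zeta\,|\,\cG_k]$. By Lemma~\ref{lem:estimation},
$\|r-r_k\|_p\leq C_p2^{-k}$, while $\zeta$, $\zeta_k$ and $S_k-S_0$ are
bounded by $C_p$ in $L^p$. For $n\geq1$ we have
\[
  |n-y|\leq\sqrt n\,|\zeta|(2+|\zeta|),\qquad
  |y-r_k^2|\leq\sqrt n\,|r-r_k|(2+|\zeta|+|\zeta_k|) .
\]

For the first term of (\ref{eq:split}) we take
\[
  \Theta=1_{n\geq1}(S^2-S_0^2)(n-y),\qquad
  \Theta_k=1_{n\geq1}(S_k^2-S_0^2)(n-r_k^2) .
\]
These are integrable, as $S,r,\sqrt n\in L^4$. On $\{n\geq1\}$,
\[
  \Theta-\Theta_k=(S^2-S_k^2)(n-y)+(S_k^2-S_0^2)(r_k^2-y) .
\]
The hypotheses of Lemma~\ref{lem:chain} therefore hold with
$G_k=\sqrt n\,(S+S_k+S_0)$ and
\[
  W_k=|S-S_k|\,|\zeta|(2+|\zeta|)+|S_k-S_0|\,|r-r_k|(2+|\zeta|+|\zeta_k|) .
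\]
So $\E[\av{\Theta h}^2/G]\leq C_\delta\,\eta^{1-\delta}$.

For the second term let $Z=|S-S_0|(1+|\zeta|)$, so that $\|Z\|_p\leq C_p$.
For $n\geq1$ we have $y\leq r\sqrt n(1+|\zeta|)$, and hence
$|S^2-S_0^2|\,y\leq\sqrt n(S+S_0)Zr$. By the Cauchy--Schwarz inequality,
\begin{equation} \label{eq:second}
  \E\big[D^2\av{(S^2-S_0^2)y}^2/G;\,n\geq1\big]\leq4\,\E[Z^2r^2D^2] .
\end{equation}
We claim that $\|rD\|_p\leq C_p$. Put $a=\av{\zeta^2}^{1/2}$, so that
$\|a\|_p\leq C_p$. Since $\av{(r-r_0)^2}\leq a^2$,
$\av{(r+r_0)^2}\leq4\av y$ and $|h|\leq2$,
\[
  \av y|D|=|\av{(r^2-r_0^2)h}|\leq4a\av y^{1/2} .
\]
Minkowski's inequality gives $\sqrt n\leq\av y^{1/2}+a$, so that
$r\leq\av y^{1/2}+a+|\zeta|$. With $|D|\leq2$ we conclude that
$r|D|\leq6a+2|\zeta|$, which proves the claim. By H\"older's inequality and
(\ref{eq:yD}), for $0<\delta'<1$,
\[
  \E[Z^2r^2D^2]\leq\big(\E[yD^2]\big)^{1-\delta'}
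     \big(\E[Z^{2/\delta'}r^2D^2]\big)^{\delta'}
  \leq C_{\delta'}\,\eta^{(1-\delta')^2} .
\]
Choose $\delta'$ with $(1-\delta')^2=1-\delta$. Then (\ref{eq:split}) and
(\ref{eq:second}) give $\E[V;\,n\geq1]\leq C_\delta\,\eta^{1-\delta}$.
\end{proof}

\section{Summation over the sites\label{sec:sum}}

We now choose a profile for which (\ref{eq:gain}) holds at all sites at once,
with numbers $\eta_i$ whose sum is small.

\begin{lemma} \label{lem:marginal}
If $X^+(0)$ and $X^-(0)$ have the same law, with
$\E\|X^\pm(0)\|^2<\infty$, then $X^+(T)$ and $X^-(T)$ have the same law for
every $T>0$.
\end{lemma}

\begin{proof}
In this proof constants may also depend on $T$ and on the initial law. For
$m\geq1$ put $\varepsilon=2^{-m}$ and
\[
  \Phi_m(t)=\sup_\lambda\big(F(t,\lambda)-\varepsilon\Pi(\lambda)\big) ,
\]
where $\lambda$ runs over all profiles. Then $0\leq\Phi_m\leq\Phi_{m+1}\leq1$
and $\Phi_m(0)=0$.

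The supremum may be restricted to the profiles with
$\Pi(\lambda)\leq1/\varepsilon$. They satisfy
$\lambda_i\leq\varepsilon^{-2}w_i^2$. Since $\Pi$ is lower semicontinuous,
they form a compact set in the product topology. A $\lambda$-sample and a
$\lambda'$-sample can be coupled so that they differ with probability at most
$\sum_i|\lambda_i-\lambda_i'|\,\E X_i$. By (\ref{eq:defF}),
$|F(t,\lambda)-F(t,\lambda')|$ is at most four times this sum. So
$F(t,\cdot)$ is continuous on the compact set, and the supremum is attained.
By Lemmas~\ref{lem:moment} and~\ref{lem:domain} the functions
$Q(\cdot,\lambda,v)$ with $\Pi(\lambda)\leq1/\varepsilon$ and $|v|\leq1$ have
a common Lipschitz constant on $[0,T]$. Hence $\Phi_m$ is Lipschitz on
$[0,T]$.

Let $t\in(0,T)$ be a point where $\Phi_m$ is differentiable. Let $\lambda$ be
a maximizing profile at $t$, and let $v$ be the corresponding optimal
function. Then $\Phi_m(s)\geq Q(s,\lambda,v)-\varepsilon\Pi(\lambda)$ for all
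$s$, with equality at $s=t$. By (\ref{eq:defH}),
\[
  \Phi_m'(t)=\sum_iH_i .
\]
If $\lambda=0$ every $H_i$ vanishes. Otherwise we use the maximality of
$\lambda$, the subadditivity of $\Pi$ and (\ref{eq:atom}). They give
\[
  F(t,\lambda+c\lambda_iu^i)-F(t,\lambda)
  \leq\varepsilon\Pi(c\lambda_iu^i)\leq\eta_i\sqrt c ,\qquad
  \eta_i=C\varepsilon\sqrt{\lambda_i}/w_i .
\]
Using $\lambda$ as a competitor in the definition of $\Phi_{m+1}(t)$, we also
get
\begin{equation} \label{eq:sumeta}
  \sum_i\eta_i=C\varepsilon\Pi(\lambda)
  \leq2C\big(\Phi_{m+1}(t)-\Phi_m(t)\big) .
\end{equation}

Let $J$ be the ball with center $o$ and radius
$10\,\theta^{-1}\log(1/\varepsilon)$. By (i) it has at most $Cm^\nu$ points.
Outside $J$ we have $w_i\leq\varepsilon^5w_i^{1/2}$. Thus (\ref{eq:crude})
and Lemma~\ref{lem:moment} yield
\[
  \sum_{i\notin J}|H_i|\leq C\varepsilon^{-4}\sum_{i\notin J}w_i
  \leq C\varepsilon .
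\]
Inside $J$ we apply Proposition~\ref{prop:site} with $\delta=1/(\nu+1)$, for
which $\nu\delta=1-\delta$. By H\"older's inequality,
\[
  \sum_{i\in J}H_i\leq C(\#J)^\delta\Big(\sum_i\eta_i\Big)^{1-\delta}
  \leq C\Big(m\sum_i\eta_i\Big)^{1-\delta} .
\]
Together with (\ref{eq:sumeta}) this shows that, for almost every
$t\in(0,T)$,
\[
  \Phi_m'(t)\leq C\big(m(\Phi_{m+1}(t)-\Phi_m(t))\big)^{1-\delta}+C2^{-m} ,
\]
with $C$ independent of $m$. Put $a_m=\int_0^T(\Phi_{m+1}-\Phi_m)\,\dd t$.
Integration and Jensen's inequality give
\[
  \Phi_m(T)\leq C(ma_m)^{1-\delta}+C2^{-m} .
\]
Now $a_m\geq0$ and $\sum_ma_m\leq T$, so $\liminf_mma_m=0$. The sequence
$\Phi_m(T)$ is non-negative and non-decreasing, and it must therefore vanish
identically. Thus $F(T,\lambda)\leq2^{-m}\Pi(\lambda)$ for every profile
$\lambda$ and every $m$, that is, $F(T,\lambda)=0$.

It follows that $\lambda$-samples of $X^+(T)$ and of $X^-(T)$ have the same
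law. Their generating functions are
\[
  \E\exp\Big(-\sum_j\lambda_j(1-z_j)X^\pm_j(T)\Big),\qquad z\in[0,1]^I .
\]
Taking $\lambda=cu^o$ with $c$ arbitrarily large, we see that any finite set
of coordinates has the same Laplace transform for both solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Existence was shown in section~\ref{sec:existence}. Uniqueness follows from
Lemma~\ref{lem:marginal} by the usual induction \cite[Theorem 4.4.2]{EK},
which we recall because of the moment condition. Let $X^\pm$ have the same
initial law. By conditioning on $\|X^\pm(0)\|\leq R$ we may assume that the
initial values are bounded.

Suppose that the laws of $(X^\pm(t_1),\ldots,X^\pm(t_k))$ agree, where
$t_1<\dots<t_k$. Let $g$ be a bounded positive measurable function of this
vector, normalized to have mean one. Under the measures with density $g$, the
processes $X^\pm(t_k+\cdot)$ are solutions with a common initial law. This
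law has a finite second moment, by Lemma~\ref{lem:moment}. By
Lemma~\ref{lem:marginal} the laws of $X^\pm(t_{k+1})$ under these measures
agree for all $t_{k+1}>t_k$. Since $g$ is arbitrary, the joint laws at $k+1$
times agree.
\end{proof}

\section{The Markov property\label{sec:feller}}

\begin{proof}[Proof of Theorem~\ref{th:feller}]
By Theorem~\ref{th:main} the only possible limit point in
Lemma~\ref{lem:tight} is $\PP_x$. This proves the convergence statement. The
case $J_m=I$ is the continuity of $x\mapsto\PP_x$.

In particular this map is measurable. For a probability measure $\mu$ on
$\cE$, the mixture $\int\PP_x\,\mu(\dd x)$ solves the local martingale problem
for $\sum_iA_i$. It is thus the law of a solution, and so of every solution,
with initial law $\mu$. Let $X$ be a solution and let $T$ be a finite
stopping time. Condition on an event of positive probability that is
determined at time $T$. Then $X(T+\cdot)$ is again a solution. Its law is
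therefore $\int\PP_x\,\mu(\dd x)$, where $\mu$ is the conditional law of
$X(T)$. This is the strong Markov property.
\end{proof}

\section{Rates for which the assumptions hold}

Call a family $(f_i)_{i\in I}$ of non-negative functions on $\cE$
\emph{regular} if the $f_i(0)$ are bounded and each $f_i$ satisfies
(\ref{eq:lip}), with a constant independent of $i$. Assumptions (ii) and
(iii) say that $(\beta_i)$ and $(\gamma_i)$ are regular.

\begin{proposition} \label{prop:examples}
(a) If $0\leq c_i\leq C$ and $0\leq q_{ij}\leq C\e^{-4\theta\varrho(i,j)}$,
then the family $f_i(x)=c_i+\sum_jq_{ij}x_j$ is regular.

(b) Let $(f_i^1),\ldots,(f_i^m)$ be regular and let
$G:[0,\infty)^m\to[0,\infty)$. If
$s\mapsto G(s_1^2,\ldots,s_m^2)^{1/2}$ is Lipschitz on $\R^m$, then the
family $G(f_i^1,\ldots,f_i^m)$ is regular.

(c) The condition in (b) holds for the sum, the maximum and the minimum. It
also holds for every non-negative $G\in C^2([0,\infty)^m)$ for which all the
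functions $\partial_aG(z)$ and $\sqrt{z_az_b}\,\partial_a\partial_bG(z)$ are
bounded.
\end{proposition}

\begin{proof}
In (a), $\sqrt{f_i(x)}$ is the $\ell^2$ norm of the vector with entries
$\sqrt{c_i}$ and $\sqrt{q_{ij}x_j}$, so (\ref{eq:lip}) follows from the
triangle inequality. Part (b) is a composition of Lipschitz bounds, and the
first sentence of (c) is immediate. For the second, the function
$g(s)=G(s_1^2,\ldots,s_m^2)$ is non-negative and $C^2$ on all of $\R^m$, and
its Hessian is bounded in norm by some $L>0$. Taylor's formula gives
\[
  0\leq g\big(s-L^{-1}\nabla g(s)\big)\leq g(s)-\frac{|\nabla g(s)|^2}{2L} ,
\]
which is Glaeser's inequality \cite{Gl}. Hence the gradient of
$\sqrt{g+\varepsilon}$ is bounded by $\sqrt{L/2}$ for every $\varepsilon>0$.
\end{proof}

For the system (\ref{eq:cyclic}) with
$0\leq q_a(k,l)\leq C\exp(-c|k-l|^\tau)$, take
\[
  I=\Z^d\times\Z/M\Z,\qquad
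  \varrho\big((k,a),(l,b)\big)=|k-l|^\tau+1_{a\neq b},\qquad
  0<\theta\leq c/4 .
\]
Then (i) holds with $\nu=d/\tau$. Let $\kappa=\sup_{k,a}\sum_lq_a(k,l)$. The
rates
\[
  \beta_{(k,a)}(x)=\sum_lq_a(l,k)x^a_l+\Big(\kappa-\sum_lq_a(k,l)\Big)x^a_k,
  \qquad\gamma_{(k,a)}(x)=c_ax_k^{a+1}
\]
are regular by part (a). So Theorems~\ref{th:main} and~\ref{th:feller} apply
to all initial values with $\sum_{k,a}\exp(-\theta|k|^\tau)x_k^a<\infty$. In
the same way one may add mutation between types, replace the cycle by any
network with additive catalysts, and let the catalysts act at a distance. By
(b) and (c) the branching rate may also be a nonlinear function of the
catalysts, for instance one that vanishes below a threshold.

Finally, a planar version of Girsanov's example \cite{Gi} shows that H\"older
continuity of the square roots is not enough. Let $I=\{1,2\}$, $\kappa=0$,
$\beta_i=0$, $x^*=(1,1)$ and $0<\alpha<1$. Let $\chi\geq0$ be smooth, with
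compact support in $(0,\infty)^2$ and equal to $1$ near $x^*$. Put
\[
  g(x)=\chi(x)^2|x-x^*|^{2\alpha},\qquad\gamma_i(x)=\frac{g(x)}{2x_i} .
\]
Then $\sqrt{\gamma_i}$ is H\"older continuous of order $\alpha$ in
$(\sqrt{x_1},\sqrt{x_2})$, and (\ref{eq:sde}) reads
$\dd X=\sqrt{g(X)}\,\dd B$. One solution is $X\equiv x^*$. For a planar
Brownian motion $W$ starting at $x^*$ we have
$\E\int_0^1|W_s-x^*|^{-2\alpha}\,\dd s<\infty$. The time change of $W$ by the
inverse of $\int_0^tg(W_s)^{-1}\dd s$, stopped on reaching $\{\chi=0\}$, is
therefore a second, non-constant solution starting at $x^*$.

\end{document}
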